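\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,enumitem,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{que}[thm]{Question}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}

\newcommand{\Step}[1]{\smallskip\noindent{\it Step #1.}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\frakm}{\mathfrak{m}}
\newcommand{\frakp}{\mathfrak{p}}
\newcommand{\uGL}{\mathbf{GL}}
\newcommand{\uPGL}{\mathbf{PGL}}
\newcommand{\umu}{\boldsymbol{\mu}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
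\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Gal}{Gal}

\title{Purity for Torsors over Tame Orbifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a reductive group over a field. Purity predicts that a
$G$-torsor over the fraction field of a regular local ring extends to
the ring if it extends in codimension $1$. We consider this question in
the presence of a tame finite group action on a power series ring, that
is, for the formal germ of a tame orbifold. We show that the answer is
negative in general, already for conics in dimension $3$. It is
positive for every $G$ if the finite group is diagonalizable and either
the dimension is at most $4$, or the group is cyclic, or it is an
$\ell$-group of rank $2$.

As an application, we prove Abhyankar's Lemma for reductive groups over
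divisors with at most four branches, in any dimension: a torsor that is
tamely ramified along such a normal crossing divisor, and unramified
elsewhere, is generically a loop torsor. More branches are allowed when
all but three of the ramification indices are pairwise coprime. We do
not settle the general case of five or more branches.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $k_0$ be a field and let $G$ be a smooth affine $k_0$-group whose
identity component is reductive. Let $A=k_0[[f_1,\dots,f_N]]$, let $K$
be the fraction field of $A$, and let $\xi$ be a $G$-torsor over $K$.
When $G$ is finite, two classical theorems describe $\xi$ in terms of
its behavior at the height-one primes of $A$:
\begin{enumerate}[label=(\roman*)]
\item (Zariski--Nagata Purity.) If $\xi$ is unramified at all these
primes, then it extends to $A$.
\item (Abhyankar's Lemma.) If $\xi$ is unramified away from
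$f_1\cdots f_r=0$ and tamely ramified along this divisor, then it is
built from a torsor over $k_0$ and roots of $f_1,\dots,f_r$.
\end{enumerate}
Both statements make sense for general $G$. The torsors in the
conclusion of (ii) are then known as \emph{loop torsors}; we recall the
definition in Section~\ref{sec:abhyankar}.

Whether (i) holds for reductive groups was asked by
Colliot-Th\'el\`ene and Sansuc \cite[Question~6.4]{CTS}, who proved it
in dimension $2$. We refer to \cite[\S3.2]{Ces} and \cite[\S4]{EKW} for
surveys of the groups that were treated later, and to \cite{AW} for
counterexamples over non-local bases. As for (ii), Chernousov, Gille and
Pianzola \cite{CGP} proved its analogue for Laurent polynomial rings: in
characteristic $0$, every torsor over such a ring is Zariski-locally a
loop torsor. Gille \cite{Gi24} then introduced loop torsors over the
complement of a normal crossing divisor in a henselian regular local
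ring. This raises the question of whether they account, generically, for
all tame torsors.

\medskip

Statement (ii) is a purity statement for a root stack. It is thus a
special case of the following problem, which is the subject of this
work.

\begin{quote}
\emph{Orbifold purity.} Let a finite \'etale $k_0$-group of order
invertible in $k_0$ act linearly and faithfully on
$k_0[[x_1,\dots,x_N]]$. Suppose that an equivariant $G$-torsor over the
fraction field extends equivariantly in codimension $1$. Does it extend
equivariantly to the whole ring?
\end{quote}

We show that the answer is ``no'' in general. There is a counterexample
with $N=3$, $k_0=\C$ and $G=\uPGL_2$
(Theorem~\ref{TH:counterexample}). On the other hand, suppose that the
finite group is diagonalizable with character group $M$, and that it
acts on the variables with weights $\chi_1,\dots,\chi_N\in M$. Our main
result (Theorem~\ref{TH:purity}) says that the answer is ``yes'' for
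every $G$ in each of the following cases:
\begin{enumerate}[label=(\alph*)]
\item all but at most three of the weights lie in a cyclic subgroup of
$M$;
\item $M$ is an $\ell$-group generated by two elements, for some prime
$\ell$.
\end{enumerate}
Case (a) includes all cyclic groups in any dimension, and all
diagonalizable groups when $N\leq 4$. No assumption is made on the type
of $G$, on its isotropy, or on the field $k_0$.

It follows that (ii) holds for every $G$ and every $N$ provided
$r\leq 4$. It also holds for any $r$ if all but three of the
ramification indices are pairwise coprime
(Theorem~\ref{TH:abhyankar}). For example, if $k_0$ has characteristic
$0$ and $N\leq 4$, then the $G$-torsors over $K$ that are unramified away
from $f_1\cdots f_N=0$ correspond bijectively to the $G$-torsors over
the iterated Laurent series field $k_0((f_1))\cdots((f_N))$
(Corollary~\ref{CR:classification}).

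These results fall short of a complete proof of (ii). We do not treat
five or more branches in general, nor rings of mixed characteristic.

\medskip

We now describe the method. An equivariant torsor that extends in
codimension $1$ is defined away from a closed set $Z$ of codimension at
least $3$. If some invariant formal curve is not contained in $Z$, one
can translate along it and use formal patching to obtain a torsor over a
projective line. However, the invariant curves may all lie in $Z$, as
happens with the coordinate axes when there are four branches. We use
instead a curve that is invariant only under a subgroup, together with
its conjugates. They are glued into an equivariant family of curves of
genus $0$, whose generic fiber is $\bbP^1$ and whose closed fiber is a
union of lines through a point. Although the group permutes these lines,
the generic fiber has two invariant points. Comparing the torsors at
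these points removes one variable.

The patching we use is that of Harbater and Stevenson \cite{HS}.
Smoothing a union of conjugate rational curves in order to obtain a
rational curve over the base is an idea of Koll\'ar, e.g.\ see
\cite{Kol}. Equations like those of our family appear in Polishchuk
\cite{Pol}.

\medskip

Section~\ref{sec:prelim} gathers the facts on equivariant torsors that
we need. In Section~\ref{sec:curve}, we construct the family of curves
and prove the patching result. Orbifold purity is established in cases
(a) and (b) in Section~\ref{sec:purity}, and the counterexample is given
in Section~\ref{sec:counter}. Section~\ref{sec:abhyankar} contains the
application to Abhyankar's Lemma.

\subsection*{Notation}

Unless stated otherwise, $k_0$ and $G$ are as above, and a torsor means
a $G$-torsor. We fix a finite Galois extension $k/k_0$ and a finite
group $\Gamma$ acting on $k$ by $k_0$-automorphisms. We always assume
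that \emph{the kernel of this action has order invertible in $k$}. This
assumption passes to subgroups of $\Gamma$.

A \emph{$\Gamma$-ring} is a commutative $k$-algebra with an action of
$\Gamma$ extending the action on $k$. An \emph{equivariant torsor} over
a scheme with a $\Gamma$-action is a torsor with a compatible
$\Gamma$-action that commutes with the action of $G$. It is
\emph{constant} if it is isomorphic to the pullback of an equivariant
torsor over $k$. If $\Gamma$ acts faithfully on a field $F$, then Galois
descent identifies equivariant torsors over $F$ with torsors over
$F^\Gamma$.

\section{Preliminaries on Equivariant Torsors}
\label{sec:prelim}

\begin{dfn}
Let $R$ be a regular local $\Gamma$-ring. A \emph{model} over $R$ is an
equivariant torsor $E\to U$, where $U$ is a $\Gamma$-stable open
subscheme of $\Spec R$ containing all primes of height $\leq 1$.
\end{dfn}

\begin{remark}\label{RM:models}
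Suppose that an equivariant torsor over $\Frac R$ extends equivariantly
to the semilocalization of $R$ at each $\Gamma$-orbit of height-one
primes. Then it is the generic fiber of a model.

Indeed, it spreads out to a stable dense open $U$, which misses only
finitely many such orbits. Let $O$ be one of them, and spread out the
extension at $O$ to a stable open $V\supseteq O$. The generic
isomorphism between the two torsors is defined on a stable dense open
$V'\subseteq U\cap V$. The closure of $(U\cap V)-V'$ does not meet $O$.
After removing it from $V$, we can glue the two torsors and proceed to
the next orbit.
\end{remark}

The first part of the next lemma is essentially
\cite[Th\'eor\`eme~6.13]{CTS}.

\begin{lem}\label{LM:restriction}
Let $E\to U$ be a model over a regular local $\Gamma$-ring $R$.
\begin{enumerate}[label=(\roman*)]
\item $E$ extends to a model whose base contains all primes of height
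$\leq 2$.
\item Let $H\subseteq\Spec R$ be a $\Gamma$-stable regular divisor. Then
$E|_{U\cap H}$ extends to a model over $H$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Embed $G$ in some $\uGL_s$. The quotient $\uGL_s/G$ is affine,
because the identity component of $G$ is reductive. The torsor $E$
amounts to a vector bundle on $U$ and a section of the associated
$(\uGL_s/G)$-bundle. The direct image of the vector bundle on $\Spec R$
is an equivariant reflexive sheaf. The locus $U'$ where it is locally
free is therefore stable, and it contains all primes of height $\leq 2$.
The section extends uniquely to $U'$, since its target is affine over
$U'$ and $U'-U$ has codimension $\geq 2$. The extension is equivariant
by uniqueness.

(ii) Restrict the model in (i) to $U'\cap H$.
\end{proof}

\begin{lem}\label{LM:hensel}
Let $B$ be a complete noetherian local $\Gamma$-ring with residue field
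$\kappa$. Two equivariant torsors over $B$ that are isomorphic over
$\kappa$ are isomorphic. In particular, if $\kappa=k$, then every
equivariant torsor over $B$ is constant.
\end{lem}

\begin{proof}
The scheme of isomorphisms between the two torsors is smooth and affine
over $B$, and it carries a $\Gamma$-action. Given a $\Gamma$-fixed
section modulo $\frakm_B^j$, its lifts modulo $\frakm_B^{j+1}$ form a
principal homogeneous space under a $\kappa$-vector space $V$ with a
semilinear $\Gamma$-action. Let $I$ be the kernel of the action of
$\Gamma$ on $\kappa$. Its order is invertible in $\kappa$, so
$\HH^1(\Gamma,V)=\HH^1(\Gamma/I,V^I)$, and this group vanishes by Galois
descent and the additive Hilbert~90. Thus, a fixed lift exists, and we
can pass to the limit.
\end{proof}

We shall rely on the following two known results.

\begin{thm}\label{TH:known}
Let $L$ be a field extension of $k_0$.
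\begin{enumerate}[label=(\roman*)]
\item The fibers of a torsor over $\bbP^1_L$ at any two $L$-points are
isomorphic.
\item The map $\HH^1(L,G)\to\HH^1(L((u)),G)$ is injective.
\end{enumerate}
\end{thm}

\begin{proof}
(i) After twisting $G$, we may assume that one of the fibers is trivial.
Every finite \'etale cover of $\bbP^1_L$ comes from $L$. Hence the
torsor reduces to the identity component of $G$ in such a way that this
fiber remains trivial. By a theorem of Gille
\cite[Corollaire~3.10]{Gi02}, a torsor over $\bbP^1_L$ under a connected
reductive $L$-group that is trivial at an $L$-point is Zariski-locally
trivial. The other fiber is therefore trivial as well.

(ii) This holds for every affine algebraic group by Florence and Gille
\cite{FG}.
\end{proof}

\section{A Degeneration of the Projective Line}
\label{sec:curve}

In this section and the next, $M$ is a finite abelian group of order
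invertible in $k_0$, and $k$ is obtained by adjoining the $|M|$-th roots
of unity to $k_0$. We take
\[
\Gamma=\Hom(M,k^\times)\rtimes\Gal(k/k_0).
\]
An element $z$ of a $\Gamma$-ring has \emph{weight} $\chi\in M$ if it is
fixed by $\Gal(k/k_0)$ and $g(z)=g(\chi)z$ for all
$g\in\Hom(M,k^\times)$. Put
\[
R=k[[x_1,\dots,x_N]],
\]
where $x_i$ has weight $\chi_i$ and $\chi_1,\dots,\chi_N$ generate $M$.
Then $\Gamma$ acts faithfully on $R$. By Galois descent,
$\Gamma$-equivariant objects over $R$ are the same as objects over
$k_0[[x_1,\dots,x_N]]$ that are equivariant for the diagonalizable group
with character group $M$.

\medskip

Fix $\psi\in M$ and let $d$ be its order. Let $y$ be a new variable of
weight $\chi_1$. Put $S=R[[y]]$ and $F=\Frac S$, and let $\frakm$ be the
maximal ideal of $S$. Let $\sigma$ be a further variable of weight
$\psi$, which we use as the coordinate of $\bbP^1_F$. The letters
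$\zeta$ and $\eta$ will range over the $d$-th roots of unity in $k$.
Define
\[
t_\zeta=\frac{y}{1-\zeta\sigma}\in F(\sigma).
\]
For $g\in\Hom(M,k^\times)$ and $\tau\in\Gal(k/k_0)$, we have
\begin{equation}\label{EQ:action}
g(t_\zeta)=g(\chi_1)\,t_{g(\psi)\zeta}
\qquad\text{and}\qquad
\tau(t_\zeta)=t_{\tau(\zeta)}.
\end{equation}
Thus, $\Gamma$ permutes the indices $\zeta$ transitively, and the
stabilizer of $\zeta=1$ is
\[
\Gamma_0=\Hom(M/\langle\psi\rangle,k^\times)\rtimes\Gal(k/k_0).
\]
The functions $t_\zeta$ satisfy
\begin{equation}\label{EQ:relations}
(\zeta-\eta)t_\zeta t_\eta=y(\zeta t_\zeta-\eta t_\eta).
\end{equation}
Writing $t_\zeta=T_\zeta/w$, we let
\[
\calC=\Proj S[w,(T_\zeta)_\zeta]\big/
\big((\zeta-\eta)T_\zeta T_\eta-yw(\zeta T_\zeta-\eta T_\eta)\big)_{\zeta\neq\eta}.
\]
The group $\Gamma$ acts on $\calC$ by \eqref{EQ:action}, compatibly with
its action on $S$.

\begin{lem}\label{LM:curve}
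The $S$-scheme $\calC$ is flat and projective. Its generic fiber is
$\bbP^1_F$, and its closed fiber is the reduced union of $d$ lines, any
two of which meet exactly at the point $P$ where all the $T_\zeta$
vanish.
\end{lem}

\begin{proof}
By the defining relations, the degree-$n$ part of the graded ring is
spanned over $S$ by $w^n$ and the monomials $w^{n-a}T_\zeta^a$ with
$1\leq a\leq n$. The corresponding functions $1$ and $t_\zeta^a$ form an
$F$-basis of $\HH^0(\bbP^1_F,\calO(nD))$, where $D$ is the divisor
$\sigma^d=1$. Therefore, each graded piece is a free $S$-module, and
$\calC_F=\bbP^1_F$. Modulo $\frakm$, the equations become
$T_\zeta T_\eta=0$ for $\zeta\neq\eta$.
\end{proof}

Let $B$ be the completed local ring of $\calC$ at $P$. The equations
\eqref{EQ:relations} do not involve the $x_i$, so
\begin{equation}\label{EQ:B}
B=B'[[x_1,\dots,x_N]],
\end{equation}
where $B'$ is the quotient of $k[[y,(t_\zeta)_\zeta]]$ by
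\eqref{EQ:relations}. Let $B_\zeta$ be the completed localization of $B$
at the prime generated by $\frakm$ and the $t_\eta$ with
$\eta\neq\zeta$. Its maximal ideal is $\frakm B_\zeta$ and its residue
field is $k((t_\zeta))$.

The points $\sigma=\infty$ and $\sigma=0$ of $\calC_F$ extend to
$\Gamma$-equivariant sections of $\calC$ passing through $P$. They
correspond to the $S$-algebra homomorphisms
\[
s_\infty,s_0:B\to S,\qquad s_\infty(t_\zeta)=0,\qquad s_0(t_\zeta)=y.
\]

\begin{prp}\label{PR:patching}
Let $E\to U$ be a model over a regular local $\Gamma$-ring $R'$, and let
$p:R'\to B$ be a flat local homomorphism of $\Gamma$-rings such that
$s_0p$ and $s_\infty p$ are injective. Suppose that:
\begin{enumerate}[label=(\arabic*)]
\item the closed point of $\Spec B_1$ is mapped into $U$, and
\item the pullback of $E$ to the residue field $k((t_1))$ of $B_1$ is
constant as a $\Gamma_0$-equivariant torsor.
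\end{enumerate}
Then $(s_0p)^*E$ and $(s_\infty p)^*E$ are isomorphic as
$\Gamma$-equivariant torsors over $F$.
\end{prp}

\begin{proof}
\Step{1} We first recall how to glue modules, cf.\ \cite{HS}. Consider
data consisting of a finite $B$-module $V$, finite-dimensional
$k$-vector spaces $V_\zeta$, and isomorphisms
$V\otimes_BB_\zeta\cong V_\zeta\otimes_kB_\zeta$.

Put $\calC_j=\calC\times_S\Spec(S/\frakm^j)$. The scheme $\calC_j-P$ is
the disjoint union of $d$ open subschemes $\calC_{j,\zeta}$. The
completed local ring of $\calC_j$ at $P$ is $B/\frakm^jB$, and its
punctured spectrum is $\bigsqcup_\zeta\Spec(B_\zeta/\frakm^jB_\zeta)$.
By formal gluing \cite[Theorem~2.6]{Art}, the module $V/\frakm^jV$ and
the sheaves $V_\zeta\otimes_k\calO_{\calC_{j,\zeta}}$ glue to a coherent
sheaf on $\calC_j$. These sheaves are compatible as $j$ varies, so by
Grothendieck's Existence Theorem, they come from a coherent sheaf on
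$\calC$.

The pullback of this sheaf to $B$ is $V$. Its pullback to
$\hat\calO_{\calC,z}$, for a point $z\in\calC_{1,\zeta}$, is
$V_\zeta\otimes_k\hat\calO_{\calC,z}$. The construction is functorial,
commutes with tensor products, and is compatible with the action of
$\Gamma$.

\Step{2} We apply this to the coordinate ring of $E$. By (1), all of
$\Spec B_1$ is mapped into $U$. By (2) and Lemma~\ref{LM:hensel}, there
is a $\Gamma_0$-equivariant torsor $Q_1$ over $k$ and a
$\Gamma_0$-equivariant isomorphism $E_{B_1}\cong(Q_1)_{B_1}$. Inducing
from $\Gamma_0$ to $\Gamma$ gives torsors $Q_\zeta$ over $k$ and a
$\Gamma$-equivariant isomorphism
\begin{equation}\label{EQ:branches}
\bigsqcup_\zeta E_{B_\zeta}\cong\bigsqcup_\zeta(Q_\zeta)_{B_\zeta}.
\end{equation}

Let $W$ be a finite-dimensional subcoalgebra of $k_0[G]$. For a comodule
$Y$, let $Y_W$ denote the preimage of $Y\otimes W$ under the coaction.
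Then $Y$ is the filtered union of the subcomodules $Y_W$, and we have
$k_0[G]_W=W$. Consequently, the $W$-part of the structure sheaf of a
torsor is a vector bundle on the base, and its formation commutes with
base change.

Put $Y=\HH^0(E,\calO_E)$. Since $E\to U$ is affine, $\Spec Y$ restricts
to $E$ over $U$. Each $Y_W$ is the module of sections of a vector bundle
on $U$. It is finite over $R'$, because $R'$ is normal and
$\Spec R'-U$ has codimension $\geq 2$. Using \eqref{EQ:branches}, apply
Step~1 with
\[
V=Y_W\otimes_{R'}B\qquad\text{and}\qquad V_\zeta=k[Q_\zeta]_W
\]
to get a coherent sheaf $\calB_W$ on $\calC$. By functoriality, the
inclusions, the unit, the products $Y_W\otimes Y_{W'}\to Y_{WW'}$, the
coactions and the $\Gamma$-action all glue. Thus,
$\calE=\Spec(\varinjlim_W\calB_W)$ is an affine $\calC$-scheme with
commuting actions of $G$ and $\Gamma$. Its pullback to $B$ is
$\Spec(Y\otimes_{R'}B)$. Its pullback to the completed local ring at a
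point of $\calC_{1,\zeta}$ is the base change of $Q_\zeta$.

\Step{3} We claim that $\calE$ is a torsor over $\calC_F$. It is enough
to check this over the local ring of each $z\in\calC_F$, and we may do
so after a faithfully flat base change.

Since $\calC$ is proper over $S$, the point $z$ specializes to a point
of the closed fiber. If that point is not $P$, then the claim follows
from the last sentence of Step~2. Otherwise, let $\hat z\in\Spec B$ be a
generic point of the fiber over $z$. By flatness, the height of $\hat z$
is $\dim\calO_{\calC,z}\leq 1$. As $p$ is flat, the image of $\hat z$ in
$\Spec R'$ also has height $\leq 1$, so it lies in $U$. Hence $\calE$
becomes a torsor over $B_{\hat z}$, which is faithfully flat over
$\calO_{\calC,z}$.

\Step{4} Since $\Gamma$ acts faithfully on $F$, the torsor $\calE_F$
descends to $\bbP^1_F/\Gamma$. This quotient is a form of $\bbP^1$ over
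$F^\Gamma$ on which $\sigma=0$ and $\sigma=\infty$ define rational
points, so it is a projective line. By Theorem~\ref{TH:known}(i), the
fibers of $\calE_F$ at these two points are equivariantly isomorphic.
Both points factor through $\Spec B$, so the fibers in question are the
pullbacks of $E$ to $F$ along $s_0p$ and $s_\infty p$.
\end{proof}

\section{Purity for Diagonalizable Stabilizers}
\label{sec:purity}

We keep the notation of Section~\ref{sec:curve}, and write
$L=\Frac R$. The following proposition removes one variable from a
model. The group $\Gamma$ need not act faithfully on the ring $R'$ in
its statement.

\begin{prp}\label{PR:elimination}
Let $1\leq n\leq N$, and let $E\to U$ be a model over
$R'=k[[x_1,\dots,x_n]]$. Let $\psi\in M$, and let $J$ be the set of
$i\in\{1,\dots,n\}$ with $\chi_i\notin\langle\chi_1,\psi\rangle$.
Suppose that the prime ideal $(x_i:i\in J)$ belongs to $U$.

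Then there are elements $x'_i\in x_i+x_1k_0[x_1]$ of weight $\chi_i$
$(2\leq i\leq n)$ and a model $E'$ over $k[[x'_2,\dots,x'_n]]$ such that
$E_L\cong E'_L$ equivariantly.
\end{prp}

\begin{proof}
We may number the variables so that $J=\{l+1,\dots,n\}$, where
$l\geq 1$.

\Step{1} We find a $\Gamma_0$-stable curve whose generic point lies in
$U$. By assumption, there is $h\in R'$ vanishing on $\Spec R'-U$ such
that
\[
\bar h:=h(x_1,\dots,x_l,0,\dots,0)\neq 0.
\]
Among the monomials occurring in $\bar h$, let
$x_1^{e_1}\cdots x_l^{e_l}$ be the one for which $(e_l,\dots,e_1)$ is
lexicographically smallest. Put $a_1=1$ and $b_1=0$. For $i=2,\dots,l$
in turn, choose integers $a_i$ and $b_i$ such that
\[
\chi_i=a_i\chi_1-b_i\psi
\qquad\text{and}\qquad
a_i>a_1e_1+\dots+a_{i-1}e_{i-1}.
\]
This is possible because $a_i$ can be increased by any multiple of
$|M|$. Under the substitution $x_i=t^{a_i}$, every other monomial of
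$\bar h$ has strictly larger degree than $x_1^{e_1}\cdots x_l^{e_l}$.
Thus, $h$ is not in the kernel of
\[
c:R'\to k[[t]],\qquad
c(x_i)=\begin{cases}t^{a_i}&i\leq l,\\0&i>l.\end{cases}
\]
Giving $t$ the weight $\chi_1$ makes $c$ equivariant for $\Gamma_0$.

The kernel of $c$ is generated by the elements $x_i-x_1^{a_i}$
$(2\leq i\leq l)$ and $x_i$ $(i>l)$. They are part of a regular system
of parameters, and each of them generates a $\Gamma_0$-stable ideal.
Applying Lemma~\ref{LM:restriction}(ii) for the group $\Gamma_0$ a total
of $n-1$ times, we see that the pullback of $E$ to $k((t))$ extends to a
model over $k[[t]]$. Such a model is defined on all of $\Spec k[[t]]$,
so it is constant by Lemma~\ref{LM:hensel}.

\Step{2} We translate along this curve and its conjugates. Define
$\delta_i\in B'$ by
\[
\delta_i=\sum_\zeta\zeta^{b_i}t_\zeta^{a_i}\quad(i\leq l),
\qquad\qquad\delta_i=0\quad(i>l).
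\]
By \eqref{EQ:action}, $\delta_i$ is fixed by $\Gal(k/k_0)$. For
$i\leq l$, an element $g\in\Hom(M,k^\times)$ multiplies it by
$g(\chi_1)^{a_i}g(\psi)^{-b_i}=g(\chi_i)$. Therefore,
\[
p:R'\to B,\qquad p(x_i)=x_i+\delta_i
\]
is a local homomorphism of $\Gamma$-rings. By \eqref{EQ:B}, it is the
composition of the flat inclusion $R'\to B'[[x_1,\dots,x_N]]$ with an
automorphism, so it is flat.

In the residue field of $B_1$, the $x_i$ and the $t_\zeta$ with
$\zeta\neq1$ vanish. The induced map $R'\to k((t_1))$ is therefore $c$,
with $t=t_1$. By Step~1, conditions (1) and (2) of
Proposition~\ref{PR:patching} hold.

The map $s_\infty p$ is the inclusion $R'\to S$. The map $q:=s_0p$ is
given by
\[
q(x_i)=x_i+\varepsilon_i(y),
\]
where $\varepsilon_i(y)=s_0(\delta_i)\in yk_0[y]$ has weight $\chi_i$,
and $\varepsilon_1(y)=dy$. Both maps are injective. We conclude from
Proposition~\ref{PR:patching} that
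\begin{equation}\label{EQ:moved}
E_F\cong(q^*E)_F
\end{equation}
as equivariant torsors.

\Step{3} We now specialize $y$ to $-x_1/d$, noting that $d$ is
invertible in $k$. The element $u=(x_1+dy)/x_1$ is fixed by $\Gamma$,
and
\[
S=R[[x_1+dy]]\subseteq L[[u]].
\]
Put $x'_i=x_i+\varepsilon_i(-x_1/d)$ for $2\leq i\leq n$. Modulo $u$,
the map $q:R'\to L[[u]]$ sends $x_1$ to $0$ and $x_i$ to $x'_i$ for
$i\geq2$. The kernel of this reduction is the height-one prime $(x_1)$,
which lies in $U$.

Thus, both $E$ and $q^*E$ define equivariant torsors over $L[[u]]$, or
equivalently, torsors over $L^\Gamma[[u]]$. As $G$ is smooth, each of
these is the base change of its closed fiber. By \eqref{EQ:moved} and
Theorem~\ref{TH:known}(ii), the two closed fibers are isomorphic.

The first closed fiber is $E_L$. To describe the second, use
Lemma~\ref{LM:restriction}(ii) to extend the restriction of $E$ to a
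model over $R'/(x_1)$. Transport it to $k[[x'_2,\dots,x'_n]]$ along
$x_i\mapsto x'_i$, and call the result $E'$. The second closed fiber is
then $E'_L$.
\end{proof}

\begin{thm}\label{TH:purity}
Suppose that one of the following holds:
\begin{enumerate}[label=(\alph*)]
\item there is a cyclic subgroup of $M$ containing $\chi_i$ for all but
at most three values of $i$;
\item $M$ is an $\ell$-group generated by two elements, for some prime
$\ell$.
\end{enumerate}
Then the generic fiber of every model over $R=k[[x_1,\dots,x_N]]$ is
constant. In particular, it extends to an equivariant torsor over $R$.
\end{thm}

\begin{proof}
We prove the following by induction on $n$: for every choice and
ordering of coordinates of $R$ having the given weights, and for every
model $E\to U$ over $k[[x_1,\dots,x_n]]$, the torsor $E_L$ is constant.
This is clear for $n=0$, and the case $n=N$ is the theorem.

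Let $n\geq1$. We claim that, after permuting $x_1,\dots,x_n$, there is
$\psi\in M$ such that $\chi_i\notin\langle\chi_1,\psi\rangle$ for at
most two values of $i\leq n$.

In case (a), let $\psi$ generate the cyclic subgroup. If some of
$\chi_1,\dots,\chi_n$ lie outside this subgroup, arrange that $\chi_1$
is one of them. In case (b), the subgroup
$M'=\langle\chi_1,\dots,\chi_n\rangle$ satisfies
$\dim_{\F_\ell}M'/\ell M'\leq2$. It is therefore generated by at most
two of the $\chi_i$, and we take these to be $\chi_1$ and $\psi$. This
proves the claim.

By Lemma~\ref{LM:restriction}(i), we may assume that $U$ contains all
primes of height $\leq2$. Proposition~\ref{PR:elimination} then applies
and gives a model $E'$ over $k[[x'_2,\dots,x'_n]]$ with
$E_L\cong E'_L$. The elements $x'_2,\dots,x'_n,x_1,x_{n+1},\dots,x_N$
are again coordinates of $R$ with the given weights, so $E'_L$ is
constant by the induction hypothesis.
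\end{proof}

\begin{remark}
When $M=0$, the theorem reduces to statement (i) of the introduction.
In general, it asserts nothing about the model away from the generic
point. A model need not extend to $\Spec R$, as one sees from a
reflexive module that is not free.
\end{remark}

\section{A Counterexample}
\label{sec:counter}

We now show that some restriction on the finite group is necessary. Let
$k_0=k=\C$, and let $\Gamma\subseteq\mathrm{SL}_3(\C)$ be the Valentiner
group, the perfect central extension of the alternating group
$\mathrm{A}_6$ by $\Z/3\Z$. It acts faithfully on
$R=\C[[x_1,x_2,x_3]]$. Put $L=\Frac R$.

The proof uses the familiar fact that the index of a generic Brauer
class divides the degrees of the corresponding projective
representations, cf.\ \cite{KM}.

\begin{thm}\label{TH:counterexample}
For $G=\uPGL_2$, there is a model over $R$ whose generic fiber does not
extend to an equivariant torsor over $R$.
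\end{thm}

\begin{proof}
The group $\mathrm{SL}_2(\F_9)$ is a perfect double cover of
$\mathrm{A}_6$. Let
$\tilde\Gamma=\Gamma\times_{\mathrm{A}_6}\mathrm{SL}_2(\F_9)$, and let
$z$ generate the kernel of $\tilde\Gamma\to\Gamma$. Call a finite module
over $R$ or over $L$ \emph{twisted} if it carries a semilinear
$\tilde\Gamma$-action in which $z$ acts as $-1$. Every twisted
$L$-vector space contains a $\tilde\Gamma$-stable reflexive $R$-lattice:
take the double dual of the sum of the translates of any lattice.

There is no twisted $L$-vector space of dimension $1$. Indeed, a
reflexive lattice in it would be free, and its fiber at the closed point
would give a character of $\tilde\Gamma$ sending $z$ to $-1$. The cube
of this character would be a nontrivial character of
$\mathrm{SL}_2(\F_9)$.

On the other hand, twisted $L$-vector spaces are the finite modules over
a crossed product of $L$ and $\Gamma$, which is a central simple
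$L^\Gamma$-algebra. They are therefore direct sums of copies of a single
simple module $V$. The group $\mathrm{SL}_2(\F_9)$ has complex
representations of dimensions $4$ and $10$ on which its center acts by
the sign character. Tensoring them with $L$ shows that $\dim_LV$ divides
both $4$ and $10$. Hence $\dim_LV=2$.

Let $V_0$ be a stable reflexive lattice in $V$. It is locally free away
from the closed point. There, $\End_R(V_0)$ is a $\Gamma$-equivariant
Azumaya algebra of degree $2$, so it defines a model $E$.

Suppose that $E_L$ extends to an equivariant torsor over $R$. By
Lemma~\ref{LM:hensel}, it is then constant, so it is given by a
homomorphism $\Gamma\to\mathrm{PGL}_2(\C)$. This homomorphism is
trivial, because the only nontrivial finite perfect subgroup of
$\mathrm{PGL}_2(\C)$ is $\mathrm{A}_5$, which is not a quotient of
$\Gamma$. It follows that $\End_L(V)$ contains a $\Gamma$-invariant
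idempotent of rank $1$. Its image is a twisted $L$-vector space of
dimension $1$, a contradiction.
\end{proof}

By Lemma~\ref{LM:restriction}(i), there is no counterexample of smaller
dimension.

\section{An Application to Abhyankar's Lemma}
\label{sec:abhyankar}

Let $A$ be a regular local ring with fraction field $K$, and let
$f_1,\dots,f_r$ be part of a regular system of parameters. Given a tuple
$m=(m_1,\dots,m_r)$ of positive integers invertible in $A$, put
\[
A_m=A[x_1,\dots,x_r]/(x_1^{m_1}-f_1,\dots,x_r^{m_r}-f_r)
\qquad\text{and}\qquad
\umu_m=\prod_i\umu_{m_i}.
\]
Then $T_m:=\Spec(A_m\otimes_AK)$ is a $\umu_m$-torsor over $K$.

We call a $G$-torsor $\xi$ over $K$ \emph{$m$-tame} if, for every
height-one prime $\frakp$ of $A$, the pullback of $\xi$ to $T_m$ extends
to a $\umu_m$-equivariant torsor over $A_m\otimes_AA_\frakp$. When
$f_1\cdots f_r\notin\frakp$, this just says that $\xi$ extends to
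$A_\frakp$, i.e., that $\xi$ is \emph{unramified} at $\frakp$.

Suppose that $A=k_0[[f_1,\dots,f_N]]$. A torsor $Q$ over $k_0$ and a
homomorphism $\umu_m\to\Aut_G(Q)$ give rise to the torsor
$(T_m\times_{k_0}Q)/\umu_m$ over $K$. Torsors of this form are the
\emph{loop torsors} of level $m$, cf.\ \cite{CGP,Gi24}. They are
evidently $m$-tame.

\begin{thm}\label{TH:abhyankar}
Let $A=k_0[[f_1,\dots,f_N]]$. Suppose that $r\leq4$ or, more generally,
that the $m_i$ are pairwise coprime after omitting at most three of
them. Then:
\begin{enumerate}[label=(\roman*)]
\item Every $m$-tame $G$-torsor over $K$ is a loop torsor of level $m$.
\item Two $m$-tame $G$-torsors over $K$ are isomorphic if they become
isomorphic over $k_0((f_1))\cdots((f_N))$.
\end{enumerate}
\end{thm}

\begin{proof}
(i) Let $M=\prod_i\Z/m_i\Z$ be the character group of $\umu_m$, and
define $k$ and $\Gamma$ as in Section~\ref{sec:curve}. Putting $x_i=f_i$
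for $i>r$, we have
\[
R:=A_m\otimes_{k_0}k=k[[x_1,\dots,x_N]].
\]
The weights $\chi_1,\dots,\chi_r$ are the standard generators of $M$,
and the other weights are $0$. Thus, condition (a) of
Theorem~\ref{TH:purity} holds.

Let $L=\Frac R$, so that $L^\Gamma=K$. If $\xi$ is $m$-tame, then
$\xi_L$ is the generic fiber of a model by Remark~\ref{RM:models}, and
so it is constant. An equivariant torsor over $k$ is the same as a
torsor over $k_0$ with an action of $\umu_m$. Hence $\xi$ is a loop
torsor.

(ii) By (i), the two torsors come from equivariant torsors $Q$ and $Q'$
over $k$. Let $z_1,\dots,z_N$ be new variables of weights
$\chi_1,\dots,\chi_N$. By assumption, $Q$ and $Q'$ become equivariantly
isomorphic over $k((z_1))\cdots((z_N))$. The same then holds over
\[
L((z_1))\cdots((z_N))=L((u_1))\cdots((u_N)),\qquad u_i=z_i/x_i.
\]
The $u_i$ are fixed by $\Gamma$, so the field of invariants is
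$K((u_1))\cdots((u_N))$. The two torsors are therefore isomorphic over
this field. We finish by applying Theorem~\ref{TH:known}(ii) $N$ times.
\end{proof}

\begin{cor}\label{CR:henselian}
Let $A$ be an excellent henselian regular local ring containing a field,
let $G$ be a reductive $A$-group scheme, and let $m$ be as in
Theorem~\ref{TH:abhyankar}. Then every $m$-tame $G$-torsor over $K$
extends to a $G$-torsor over the root stack $[\Spec A_m/\umu_m]$.
\end{cor}

\begin{proof}
Write $\hat A=k_0[[f_1,\dots,f_N]]$. The group scheme $G_{\hat A}$ is
isomorphic to the base change of its closed fiber
\cite[XXIV, Proposition~1.21]{SGA3}. The given torsor $\xi$ stays
$m$-tame over $\Frac\hat A$, because $A\to\hat A$ is flat.

Spread $\xi$ out over $A[1/g_0]$ for some nonzero $g_0\in A$. By
Theorem~\ref{TH:abhyankar}(i), there exist an equivariant torsor over
$\hat A_m$, a nonzero $g\in\hat A$, and an equivariant isomorphism of
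this torsor with the pullback of $\xi$ over $\hat A_m[1/gg_0]$. These
data are defined over a finitely generated $A$-subalgebra $A'$ of
$\hat A$.

By Popescu's form of Artin approximation \cite{Pop}, there are
$A$-algebra homomorphisms $A'\to A$ agreeing with the inclusion
$A'\to\hat A$ modulo any given power of the maximal ideal. Choose one
that does not annihilate $g$, and base change the data along it.
\end{proof}

In characteristic $0$, tameness along the divisor is automatic.

\begin{cor}\label{CR:classification}
Suppose that $k_0$ has characteristic $0$, that
$A=k_0[[f_1,\dots,f_N]]$ and that $r\leq4$.
\begin{enumerate}[label=(\roman*)]
\item Every $G$-torsor over $K$ that is unramified at all height-one
primes of $A[1/f_1\cdots f_r]$ is a loop torsor. This applies in
particular to the generic fiber of any $G$-torsor over
$A[1/f_1\cdots f_r]$.
\item If $r=N$, then base change induces a bijection from the set of
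isomorphism classes of such torsors to
$\HH^1(k_0((f_1))\cdots((f_N)),G)$.
\end{enumerate}
\end{cor}

\begin{proof}
By a theorem of Chernousov, Gille and Reichstein \cite{CGR}, there is a
finite $k_0$-subgroup $H\subseteq G$ such that every $G$-torsor over a
field extension of $k_0$ is induced from an $H$-torsor. Let each $m_i$
be the order of $H$. By Abhyankar's Lemma for discrete valuation rings,
the pullback to $T_m$ of an $H$-torsor over $K$ extends to
$A_m\otimes_AA_{(f_i)}$. The extension is obtained by normalization, so
it is equivariant. The torsors in (i) are thus $m$-tame, and
Theorem~\ref{TH:abhyankar} gives (i) and the injectivity in (ii).

Every finite extension of $k_0((f_1))\cdots((f_N))$ is contained in one
obtained by extending $k_0$ and adjoining roots of the $f_i$. Hence
every $H$-torsor over this field is defined over
$k_0[f_1^{\pm1},\dots,f_N^{\pm1}]$. This proves the surjectivity.
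\end{proof}

With five branches, the prime ideal in
Proposition~\ref{PR:elimination} may have height $3$ for every choice of
variable and of $\psi$, and Lemma~\ref{LM:restriction} no longer places
it in $U$. We therefore leave the following open.

\begin{que}
Does Theorem~\ref{TH:purity} hold for every finite abelian group $M$ of
order invertible in $k_0$? In particular, does
Theorem~\ref{TH:abhyankar} hold for every $r$ and $m$?
\end{que}

\end{document}
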